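\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Julia sets and the universal integral means spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polynomial Julia sets approximate the universal integral means spectrum when the degree is allowed to grow. We show that in any bounded degree they miss it by a definite amount, at every exponent $0<t<2$. The obstruction is a variational identity for extremal conformal maps.
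\end{abstract}

\maketitle

\section{Introduction}

For a bounded univalent function $\phi$ in the unit disk $\DD$, put
\[
\beta_\phi(t)=\limsup_{r\to1}\frac{\log\int_{|z|=r}|\phi'(z)|^t\,|dz|}{\log\frac1{1-r}},
\qquad B(t)=\sup_\phi\beta_\phi(t).
\]
The function $B$ is the \emph{universal integral means spectrum}. For large $|t|$ a single boundary singularity is extremal. Prause \cite{prause} identified a range of complex exponents where this happens for quasidisks, and by the recent solution of Brennan's conjecture \cite{openai,BIPS} we have $B(t)=|t|-1$ for all real $|t|\ge2$.

In the remaining range Kraetzer's formula $B(t)=t^2/4$ is now known to be false \cite{openai}, although it is an upper bound \cite{BIPS}. The main question left is which domains are extremal.

Since the work of Carleson and Jones \cite{CJ} the natural candidates have been Julia sets. Quadratic ones were used in the experiments of \cite{CJ,kraetzer}, and Jones \cite{jones} conjectured that degree two already produces the universal spectrum. Beliaev, Binder, Jones and Smirnov \cite{BBJS} have recently proved that, for $t\ge0$, polynomial Julia sets do approximate it. The degrees in their construction tend to infinity, and they leave the following open \cite[Section 1.2]{BBJS}.

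\begin{problem}\label{prob}
Do polynomials of bounded degree suffice?
\end{problem}

We show that the answer is negative for every bound on the degree and at every exponent $0<t<2$. Polynomials are taken to be monic and centred. If the Julia set of $P$ is connected, $\phi_P(\zeta)=\zeta+O(1/\zeta)$ denotes the conformal map of $\{|\zeta|>1\}$ onto the basin of infinity.

\begin{theorem}\label{thm:main}
For every $d\ge2$ and $0<t<2$ there are $\eta>0$ and $C<\infty$ such that
\[
\int_{|\zeta|=r}|\phi_P'(\zeta)|^t\,|d\zeta|\le C\,(r-1)^{-B(t)+\eta},\qquad 1<r<2,
\]
for every polynomial $P$ of degree $d$ with connected Julia set.
\end{theorem}

No hyperbolicity or local connectivity is assumed. For $t=1$ the theorem bounds the $n$th coefficient of $\phi_P$ by $Cn^{B(1)-1-\eta}$, whereas the sharp exponent for univalent functions in $\{|\zeta|>1\}$ is $B(1)-1$ by \cite{CJ}.

In \cite{BBJS}, Problem \ref{prob} is phrased in terms of harmonic measure on Cantor Julia sets. We settle this version in Section \ref{se:cantor}: in bounded degree the dimension spectrum stays below the universal one at every $\alpha>1$.

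The proof has three steps.
\begin{enumerate}
\item A map whose integral means have the largest possible order satisfies an Euler--Lagrange identity. It says that the Beurling transform of a certain boundary measure is, up to a constant factor and a lower order error, the same quadratic differential in the domain and in the half-plane. This is in the tradition of Schiffer's variation. As in \cite{prause}, the errors are controlled by holomorphic dependence on the Beltrami coefficient.
\item On a Julia set the identity can be transported by the dynamics, which multiplies the measure by real-analytic weights. Nonlinearity produces so many weights that the identity cannot hold for all of them.
\item A renewal inequality turns this qualitative statement into a power gain which is stable under perturbation of the polynomial.
\end{enumerate}
The argument gives no value for $\eta$, and we do not treat negative or complex exponents.

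\subsection{Notation}
We fix $d\ge2$ and $0<t<2$, and write
\[
B=B(t),\qquad \Pi=B+1-t.
\]
We use the classical inequalities
\begin{equation}\label{eq:classical}
0<B<1,\qquad \Pi>0,
\end{equation}
see \cite[Chapters 8 and 10]{pommerenke} and \cite{makarov}. Constants $c,C$ may depend on $d$ and $t$ and change from line to line. The disk with centre $w$ and radius $r$ is $\DD(w,r)$.

\section{Uniform bounds}

We work in the upper half-plane $\HH$, with $z=x+iy$ and $\T=\R/\mathbb Z$. Let $\mathcal F$ be the class of maps $f(z)=\phi(e^{-2\pi iz})$, where $\phi(\zeta)=\zeta+O(1/\zeta)$ is univalent in $\{|\zeta|>1\}$. Let $K$ be the compact set omitted by $f$. The images of vertical lines are called \emph{rays}.

Put
\[
s_n(x)=d^{-n}|f'(x+id^{-n})|,\qquad n\ge0.
\]
By the distortion theorems, $s_n(x)\asymp\dist(f(x+id^{-n}),K)\ge cd^{-2n}$. Moreover, $s_n(x)$ changes by a bounded factor when $n$ changes by $1$ or $x$ by at most $d^{-n}$. Comparing areas shows that $\max_xs_n(x)\to0$.

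For a $d$-adic interval $I$ of length $d^{-n}$ with centre $x_I$, let
\[
z_I=x_I+id^{-n},\qquad s(I)=s_n(x_I),\qquad W(I)=s(I)^t|I|^\Pi .
\]
Then $W(I)\asymp d^{-nB}\int_I|f'(x+id^{-n})|^t\,dx$.

The definition of $B$ allows subexponential losses. These can be removed by the snowflake construction of \cite{CJ,BS}.

\begin{lemma}\label{lem:uniform}
For $f\in\mathcal F$ we have
\begin{equation}\label{eq:global}
\int_0^1|f'(x+iy)|^t\,dx\le Cy^{-B},\qquad 0<y\le1.
\end{equation}
Moreover, $\sum W(I')\le C(R)\,W(I)$, where the sum is over the $d$-adic intervals $I'\subset I$ of a given length such that $|f(z_{I'})-f(z_I)|\le R\,s(I)$.
\end{lemma}

\begin{proof}
First let $g$ be univalent in $\DD$ with $g(0)=0$, $g'(0)\ge c_0>0$ and $|g|\le1/2$. Denote by $m_g(r)$ the mean of $|g'|^t$ over $|z|=r$. We claim that
\begin{equation}\label{eq:snow}
m_g(e^{-1/n})\le C(c_0)\,n^B,\qquad n\ge2.
\end{equation}

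Let $g_k(z)=g(z^k)^{1/k}$. If $1/e\le|z|^k<1$, then $1-|g_k(z)|\asymp1/k$ and $|g_k'(z)|\asymp|g'(z^k)|$. Since $g_k$ commutes with rotation by $2\pi/k$, Koebe distortion gives, for any univalent $\Phi$,
\begin{equation}\label{eq:product}
m_{\Phi\circ g_k}(r^{1/k})\asymp m_\Phi(e^{-1/k})\,m_g(r),\qquad 1/e\le r<1,
\end{equation}
with constants depending only on $c_0$ and $t$.

The maps $\Phi^{(j)}=g\circ g_n\circ\dots\circ g_{n^{j-1}}$ converge to a univalent map $\Phi$ with $|\Phi|\le1/2$ and $\Phi'(0)\ge c_0^2$. It satisfies $\Phi=\Phi^{(j)}\circ\Phi_{n^j}$. Repeated use of \eqref{eq:product} yields
\[
m_\Phi(e^{-1/n^j})\ge c\,\bigl(c\,m_g(e^{-1/n})\bigr)^j .
\]
As $\beta_\Phi(t)\le B$, we obtain \eqref{eq:snow}.

For the second assertion of the lemma we may assume $|I|<1/6$. Then
\[
F(z)=\frac{f(x_I+|I|z)-f(z_I)}{s(I)}
\]
is univalent in $\HH\cap\DD(0,3)$ and omits a value $w_0$ with $|w_0|\asymp1$. The function $S=\sqrt{F-w_0}$ covers a disk of definite size about $S(i)$, so it omits such a disk about $-S(i)$. Hence $1/(S+S(i))$ is bounded and univalent. Where $|F|\le R+C$, its derivative is comparable in modulus to $F'$. Map the half-disk onto $\DD$ and apply \eqref{eq:snow}.

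Finally, \eqref{eq:global} is the case $I=[0,1)$.
\end{proof}

By \eqref{eq:global}, the measures
\[
d\nu_\eps=\eps\,|f'(z)|^t\,y^{B-1+\eps}\,dx\,dy\qquad\text{on }\T\times(0,1)
\]
have uniformly bounded mass. We call $f$ \emph{critical} if they have a nonzero weak limit $\nu$ along some sequence $\eps\to0$. Such a \emph{critical measure} is carried by $\T$, and we also regard it as a periodic measure on $\R$.

A critical measure lives on rays which land quickly. To express this we use times in the style of Pliss \cite{pliss}. Let $a=\Pi/4$, and call a level $n$ \emph{regular} for $x$ if
\begin{equation}\label{eq:regular}
s_l(x)\le d^{-a(l-n)}s_n(x)\qquad\text{for all }l\ge n.
\end{equation}
The part of the ray below a regular level $n$ has length at most $Cs_n(x)$.

\begin{lemma}\label{lem:regular}
Let $\nu$ be a critical measure of $f$. For all integers $n,L\ge0$,
\begin{equation}\label{eq:gap}
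\nu\{x\in\T: x\text{ has no regular level in }[n,n+L]\}\le Cd^{-\Pi L/2}.
\end{equation}
The radial limit $f(x)$ exists $\nu$-almost everywhere. Along the defining sequence,
\[
\int\varphi(z,f(z))\,d\nu_\eps\to\int\varphi(x,f(x))\,d\nu
\]
for every continuous $\varphi$.
\end{lemma}

\begin{proof}
Fix $N>n+L$, and say \emph{$N$-regular} when \eqref{eq:regular} is required only for $l\le N$. Let $X_N$ be the open set of those $x$ which have no $N$-regular level in $[n,n+L]$.

For $x\in X_N$, let $l_2$ be the first $N$-regular level after $n+L$. Let $l_1$ be the last one before $n$, or $l_1=0$ if there is none. Let $I_1\supset I_2\supset I$ be the intervals of generations $l_1,l_2,N$ containing $x$.

The maximum of $d^{al}s_l(x)$ over $l_1<l\le N$ is attained at an $N$-regular level, hence at $l_2$. Therefore
\[
cd^{-a(l_2-l_1)}s(I_1)\le s(I_2)\le Cs(I_1),\qquad |f(z_{I_2})-f(z_{I_1})|\le Cs(I_1).
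\]
Comparing areas, we see that for given $I_1$ and $l_2$ there are at most $Cd^{2a(l_2-l_1)}$ choices of $I_2$. Each of them satisfies $W(I_2)\le Cd^{-\Pi(l_2-l_1)}W(I_1)$.

By Lemma \ref{lem:uniform}, the admissible intervals $I\subset I_2$ have total weight at most $CW(I_2)$, and the intervals of generation $l_1$ have total weight at most $C$. Summing over $l_1$ and $l_2$ gives
\[
\sum_{|I|=d^{-N},\ I\cap X_N\ne\emptyset}W(I)\le Cd^{-\Pi L/2}.
\]
The sets $X_N$ increase with $N$. Hence the set $Y=\bigcup_NX_N\times[0,d^{-N})$ satisfies $\nu_\eps(Y)\le Cd^{-\Pi L/2}$. It is relatively open, so $\nu(Y)$ obeys the same bound. This is \eqref{eq:gap}, and the existence of radial limits follows.

If $x+iy\notin Y$ and $0\le y<d^{-n-L-1}$, then
\[
|f(x+iy)-f(x+id^{-n-L})|\le C\max_{l\ge n}\|s_l\|_\infty .
\]
The function $f(x+id^{-n-L})$ is continuous in $x$. Taking $n$ and $L$ large proves the last assertion.
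\end{proof}

\section{A variational identity}

To a critical measure $\nu$ of $f$ we associate the periodic holomorphic function
\begin{equation}\label{eq:E}
\EE(z)=t\int_\T\frac{f'(z)^2\,d\nu(x)}{(f(z)-f(x))^2}+2\Pi\int_\R\frac{d\nu(x)}{(z-x)^2},\qquad z\in\HH.
\end{equation}
The obvious bound for the $L^1$ norm of either term over $\T\times(\delta,1)$ is $C\log(1/\delta)$. Extremality forces cancellation.

\begin{proposition}\label{prop:EL}
If $\nu$ is a critical measure of $f$, then
\[
\int_{\T\times(\delta,1)}|\EE|\,dx\,dy\le C(\nu)\sqrt{\log(1/\delta)},\qquad 0<\delta<1/2.
\]
\end{proposition}

\begin{proof}
We use standard facts on the Beltrami equation, see \cite{AIM}. Let $\mu$ be periodic and supported in $\{\delta\le y\le1\}$, with $|\mu|\le1$. For $u\in\DD$ we define two quasiconformal maps of the plane:
\begin{itemize}
\item $V_u(w)=w+O(1/w)$ has Beltrami coefficient $uf_*\mu$;
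\item $H_u$ fixes $0$ and $1$, and has coefficient $u\mu(z)$ in $\HH$ and $u\overline{\mu(\bar z)}$ in the lower half-plane.
\end{itemize}
The map $V_u$ is conformal near $K$. The map $H_u$ is conformal near $\R$ and commutes with $z\mapsto z+1$.

For real $u$ with $|u|\le1/2$, the map $H_u$ preserves $\HH$. Then $f_u=V_u\circ f\circ H_u^{-1}$ belongs to $\mathcal F$, up to a real translation of the variable and a similarity of bounded ratio. Apply \eqref{eq:global} to $f_u$ and substitute $H_u(z)$ for $z$. This gives
\[
\int_{y<\delta/2}|V_u'(f(z))|^t\,|H_u'(z)|^{2-t}\Bigl(\frac{\im H_u(z)}y\Bigr)^{B-1+\eps}d\nu_\eps\le C.
\]
By Lemma \ref{lem:regular} we may let $\eps\to0$ and obtain
\begin{equation}\label{eq:competitor}
\int_\T|V_u'(f(x))|^t\,H_u'(x)^\Pi\,d\nu\le C.
\end{equation}

Consider the holomorphic function
\[
\Psi(u)=\int_\T\bigl(t\log V_u'(f(x))+\Pi\log H_u'(x)\bigr)\,d\nu,\qquad\Psi(0)=0.
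\]
By \eqref{eq:competitor} and Jensen's inequality, $\re\Psi\le C$ on $[0,1/2]$.

Put $L=\log(1/\delta)$. For complex $|u|\le1/2$, both maps are uniformly bi-H\"older on bounded sets. They are conformal in $\DD(f(x),c\delta^2)$ and $\DD(x,\delta)$, respectively. Hence $|\re\Psi(u)|\le CL$, and so $|\Psi''(u)|\le CL$ for $|u|\le1/4$. It follows that $\re\Psi'(0)\le C/u+CLu$ for $0<u\le1/4$. Optimising in $u$, we get $\re\Psi'(0)\le C\sqrt L$.

The first variations at $u=0$ are
\[
\dot V'(\xi)=-\frac1\pi\int_\C\frac{f_*\mu(w)}{(w-\xi)^2}\,dA(w),\qquad
\dot H'(x)=-\frac2\pi\re\int_\HH\frac{\mu(z)}{(z-x)^2}\,dA(z).
\]
There is no additive constant in the second formula, because both sides have mean zero over a period. Thus
\[
\re\Psi'(0)=-\frac1\pi\re\int_{\T\times(\delta,1)}\mu\,\EE\,dA.
\]
It remains to choose $\mu=-\overline\EE/|\EE|$.
\end{proof}

\begin{example}
The spiralling power maps of \cite{prause} illustrate the cancellation. For a complex exponent $t\notin[0,\infty)$, take $f(z)=z^\alpha$ with $\alpha=1-|t|/t$. Let $\nu$ be a point mass at the origin, and put $\Pi=|t|-\re t$. Then $t\alpha^2+2\Pi=0$, so the non-periodic analogue of \eqref{eq:E} vanishes identically.
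\end{example}

\section{Linearisation at a periodic point}\label{se:linear}

Let $P$ be a polynomial of degree $d$ with connected Julia set $J$. The corresponding map $f\in\mathcal F$ satisfies $P(f(z))=f(dz)$. For a disk $\Delta$ centred at a point $w_0\in J$, put
\[
b_m(\Delta)=d^{-m\Pi}\sum_g|g'(w_0)|^t,
\]
where $g$ runs over the holomorphic inverse branches of $P^m$ on $\Delta$.

The preimages of $f(z)$ under $P^m$ are the points $\xi_k=f((z+k)/d^m)$, and
\begin{equation}\label{eq:chain}
|(P^m)'(\xi_k)|^{-1}=d^{-m}\,\frac{|f'((z+k)/d^m)|}{|f'(z)|}.
\end{equation}
Taking $f(z)$ close to $w_0$, we find
\begin{equation}\label{eq:bm}
b_m(\Delta)\le C(\Delta)\sum_{|I|=d^{-m}}W(I)\le C(\Delta).
\end{equation}
The heart of the paper is the following improvement.

\begin{theorem}\label{thm:rigidity}
For every such $P$ and $\Delta$, we have $\frac1N\sum_{m\le N}b_m(\Delta)\to0$.
\end{theorem}

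\emph{In this section and the next we assume that Theorem \ref{thm:rigidity} fails.} Constants may depend on $P$.

By \eqref{eq:bm}, the map $f$ is then critical, as one sees by taking $\eps=1/N$. Fix a critical measure $\nu$, and let $\nu^*=f_*\nu$.

If $J$ were contained in a circle or a line, then $f'$ would be bounded near $\R$. Since $B>0$, the map $f$ would not be critical. On the other hand, a Julia set with a relatively open piece in a smooth curve lies in a circle or a line. This is due to Fatou and to Eremenko and van Strien \cite{EvS}. As $J$ is perfect, we conclude:
\begin{equation}\label{eq:fatou}
\begin{gathered}
\text{a real-analytic function which vanishes on $J$ near a point of $J$}\\
\text{vanishes identically near that point.}
\end{gathered}
\end{equation}

By a change of variables in $\nu_\eps$ and Lemma \ref{lem:regular}, the measure $\nu$ is conformal:
\begin{equation}\label{eq:conformal}
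\nu(d\cdot A)=d^\Pi\int_A|P'(f(x))|^t\,d\nu,\qquad A\subset\R.
\end{equation}
In particular, $P$ maps open $\nu^*$-null sets to null sets. Hence the support of $\nu^*$ is all of $J$.

\subsection{Accesses}
Choose a repelling periodic point $p$ which is not in the forward orbit of a critical point. Let $P^q(p)=p$, and put $\lambda=(P^q)'(p)$ and $D=d^q$. Let $\Lambda$ be the entire function with
\[
\Lambda(\lambda w)=P^q(\Lambda(w)),\qquad\Lambda(0)=p,\qquad\Lambda'(0)\ne0.
\]
Put $J'=\Lambda^{-1}(J)$.

We recall the following from \cite{EL}. The preimage under $\Lambda$ of the basin of infinity has finitely many components, and each is a universal cover of the basin. After replacing $q$ by a multiple, these components are the images of univalent maps $F_i\colon\HH\to\C\setminus\{0\}$ such that
\[
\Lambda(F_i(z))=f(\theta_i+z),\qquad F_i(Dz)=\lambda F_i(z),
\]
for some real $\theta_i$. We call the maps $F_i$ \emph{accesses}. Set
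\[
\chi=\frac{\log|\lambda|}{\log D},\qquad\Theta_i(z)=\frac{|F_i(z)|}{|z|^\chi},\qquad\kappa=D^\Pi|\lambda|^t>1.
\]
Then $\Theta_i(Dz)=\Theta_i(z)$, so $\Theta_i\asymp1$ in every sector $|x|\le Cy$.

On the set of $x\in\R$ where the radial limit $F_i(x)$ exists and is small, define
\[
d\sigma_i(x)=|\Lambda'(F_i(x))|^{-t}\,d\nu(\theta_i+x).
\]
By \eqref{eq:conformal}, $\sigma_i(DA)=\kappa\,\sigma_i(A)$. We use this relation to extend $\sigma_i$ to all $x$ where the radial limit is finite.

The measure $\rho=\sum_i(F_i)_*\sigma_i$ satisfies $\rho(\lambda A)=\kappa\rho(A)$. Near the origin it equals $|\Lambda'|^{-t}\Lambda^*\nu^*$, because the end of every ray landing near $p$ lifts to exactly one access. Thus $\rho$ is locally finite, has no atom at $0$, and has support $J'$.

A \emph{branch of length $m$} is a univalent map $g$, defined near $0$, with $P^m\circ g=\Lambda$. By the choice of $p$, the points $g(0)$ are dense in $J$. The \emph{weight} of $g$ is the function
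\[
h_g=d^{-m\Pi}|g'|^t.
\]
For each access $F=F_i$ there is a map $a_g(z)=d^{-m}(z+\theta_i+k)$, $k\in\mathbb Z$, such that
\begin{equation}\label{eq:ag}
g\circ F=f\circ a_g
\end{equation}
near the vertex of each sector. Distinct branches of length $m$ give distinct values of $k$ modulo $d^m$.

For $x\ne0$ let
\[
R(x)=\sup_{0<y\le|x|}|F(x+iy)|,
\]
so that $R(Dx)=|\lambda|R(x)$. If $R(x)$ is small, then \eqref{eq:ag} continues along the vertical segment down to $x$. Writing $\sigma=\sigma_i$, we get from \eqref{eq:conformal}
\begin{equation}\label{eq:pull}
g^*\nu^*=h_g\,\rho\ \text{ near }0,\qquad a_g^*\nu=(h_g\circ F)\,\sigma\ \text{ on }\{R<r\}.
\end{equation}
Here $r>0$ depends on $g$ only through the size of its domain.

\subsection{Symmetries}
A \emph{symmetry} is a univalent germ $\psi$ at $0$ such that $P^m\circ\Lambda\circ\psi=\Lambda$ for some $m$. The map $w\mapsto w/\lambda$ is a symmetry. A composition of symmetries is a symmetry whenever it is defined. The points $\psi(0)$ are dense in $J'$ near the origin.

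Write $N_\psi=\psi''/\psi'$. The next argument is close in spirit to \cite{EvS}.

\begin{lemma}\label{lem:two}
There are symmetries $\psi_1,\psi_2$ such that $N_{\psi_1}(0)$ and $N_{\psi_2}(0)$ are linearly independent over $\R$.
\end{lemma}

\begin{proof}
Suppose that all the numbers $N_\psi(0)$ lie on one real line through $0$. By the chain rule, so do the numbers $N_\varphi(\psi(0))\psi'(0)$, for all symmetries $\varphi,\psi$. Hence, for any two symmetries $\varphi_1,\varphi_2$, the function $\im(N_{\varphi_1}\overline{N_{\varphi_2}})$ vanishes on $J'$ near $0$. By \eqref{eq:fatou}, the functions $N_{\varphi_1}$ and $N_{\varphi_2}$ are proportional.

Assume that some symmetry $\varphi$ is not affine. Comparing $\varphi(w)$ with $\varphi(w/\lambda)$, we find $N_\varphi=cw^k$. After replacing $\varphi$ by $\lambda^{-n}\varphi$, we may also compare it with $\varphi\circ\varphi$. This gives $\varphi^k\varphi'=c'w^k$. If $\varphi(0)\ne0$, then $k=0$ and $\varphi$ is affine. If $\varphi(0)=0$, integration shows that $\varphi$ is linear. Thus all symmetries are affine.

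Let $G$ be the Green function of the basin, extended by zero. Composition with an affine symmetry multiplies $G\circ\Lambda$ by a constant. Take such a symmetry with $\psi(0)\ne0$. Its commutator with $w\mapsto\lambda w$ is a nontrivial translation which preserves $G\circ\Lambda$. Conjugating by powers of $\lambda$ gives arbitrarily short such translations, and hence a whole line of them. The subharmonic function $G\circ\Lambda$ is therefore a convex function of one real coordinate. Then $J'$ consists of at most two lines, contrary to \eqref{eq:fatou}.
\end{proof}

We replace $\psi_1,\psi_2$ by $\lambda^{-n}\psi_1,\lambda^{-n}\psi_2$ with $n$ large, and rescale the variable $w$. In this way we arrange that
\begin{itemize}
\item $\Lambda$ is univalent in $\DD$;
\item $\psi_1$ and $\psi_2$ map $\DD$ univalently into itself;
\item some branch $g_0$ maps $\DD$ univalently into $\frac12\Delta$.
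\end{itemize}
From now on all branches are defined on $\DD$, and we fix $r<1/2$ as in \eqref{eq:pull}.

\begin{lemma}\label{lem:theta}
For some access, $\sigma_i\{x:\Theta_i(x)>\inf_\HH\Theta_i\}>0$. Moreover, $\chi<2$.
\end{lemma}

\begin{proof}
Suppose that the first assertion fails. Then for each $i$ we have $|F_i(x)|=c_i|x|^\chi$ for $\sigma_i$-almost every $x$. Here $c_i>0$ whenever $\sigma_i\ne0$.

Take a symmetry with $0<|\psi(0)|<1$. Near the vertex of a sector,
\[
\psi(F_i(z))=F_{i'}(x_i+d^{-m}z)
\]
for some $i'$ and some real $x_i\ne0$. By \eqref{eq:pull}, this change of variable takes $\sigma_i$ to a measure equivalent to $\sigma_{i'}$ on the set where $R$ is small. Thus, for $\sigma_i$-almost every $x$, with $w=F_i(x)$, and for all large $n$,
\[
|\psi(\lambda^{-n}w)|=c_{i'}\,|x_i+d^{-m}D^{-n}x|^\chi .
\]
Take logarithms and expand. With $b=\psi'(0)/\psi(0)$ and a real constant $c_i'\ne0$, we get
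\[
\re(b\lambda^{-n}w)+O(|\lambda|^{-2n})=c_i'D^{-n}x\,(1+o(1)).
\]

Multiply by $|\lambda|^n$ and let $n\to\infty$ along a sequence with $(\lambda/|\lambda|)^n\to1$. If $\chi>1$, this is absurd. If $\chi<1$, we get $\re(bw)=0$. If $\chi=1$, we get $\re(bw)=\pm c_i'|w|/c_i$. Hence $\rho$ is carried by finitely many half-lines, contrary to \eqref{eq:fatou}.

Now let $F$ be an access as in the first assertion. It maps the half-annulus $\HH\cap\{1<|z|<D\}$ injectively into the torus $\C^*/\lambda^{\mathbb Z}$. By the Cauchy--Schwarz inequality along radii,
\[
\pi\chi\log|\lambda|\le\int_{\HH\cap\{1<|z|<D\}}|F'/F|^2\,dA\le2\pi\log|\lambda|.
\]
Equality on the left would make $\Theta_i$ constant, which it is not.
\end{proof}

We fix such an access and drop the index $i$.

Since $J$ need not be locally connected, the function $R$ need not be small near $0$. The next lemma shows that the exceptions are negligible to all orders. For a branch $g$, let $\tau_g$ be the restriction of $a_g^*\nu$ to $\{R\ge r\}$.

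\begin{lemma}\label{lem:flat}
For every $A>0$ and all integers $m,k\ge0$,
\begin{equation}\label{eq:flat}
\sum_{g\text{ of length }m}\tau_g\bigl([-D^{-k},D^{-k}]\bigr)\le C(A)\,D^{-Ak}.
\end{equation}
Moreover, $\int(1+R(x))^A(1+|x|)^{-M}\,d\sigma<\infty$ for all sufficiently large $M$.
\end{lemma}

\begin{proof}
We first observe that $y|F'(z)/F(z)|\to0$ as $\Theta(z)\to\infty$. Both quantities are invariant under $z\mapsto Dz$, so we may assume $1\le|F(z)|<|\lambda|$, and then $z\to0$. If the observation were false, Koebe's theorem would give infinitely many disjoint disks of equal radius in a bounded set.

Integrating downwards along vertical lines, we obtain $\Theta(z)\le C(\eps)(|z|/y)^\eps$ for every $\eps>0$. Hence, for any $\delta>0$, any integer $A>1$ and all large $k$,
\[
|F(x+iy)|\le\delta\qquad\text{when }|x|\le D^{-k},\quad D^{-Ak}\le y\le D^{-k}.
\]
In particular, \eqref{eq:ag} holds on this rectangle for every branch.

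Suppose that $|x|\le D^{-k}$ and that $a_g(x)$ has a regular level in $[m+qk,m+qAk]$. At this level the ray is within $C\delta|g'(0)|$ of the point $g(0)\in J$. By regularity, the rest of the ray has length at most $C\delta|g'(0)|$. For small $\delta$ it therefore stays in $g(\DD(0,r/2))$, and so $R(x)<r$.

The intervals $a_g([-D^{-k},D^{-k}])$ are disjoint modulo $1$ for different $g$ of length $m$. Since $A$ is arbitrary, \eqref{eq:flat} follows from \eqref{eq:gap}.

Finally, homogeneity gives
\[
\sigma\{|x|\le1,\ |\lambda|^{k-1}r\le R<|\lambda|^kr\}
=\kappa^k\,\sigma\{|x|\le D^{-k},\ r/|\lambda|\le R<r\}.
\]
Apply \eqref{eq:flat} to $g=\Lambda$, with $r/|\lambda|$ in place of $r$. It shows that this quantity decays faster than any exponential in $k$. Thus $R^A$ is $\sigma$-integrable on $[-1,1]$, and the last assertion follows by homogeneity.
\end{proof}

\section{Rigidity}

Let $\mathcal H$ be the set of all limits, along subsequences, of the averages
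\begin{equation}\label{eq:H}
\frac1N\sum_{g\in\mathcal G_N}h_g,\qquad N\to\infty,
\end{equation}
where $\mathcal G_N$ is any set of branches of length at most $N$.

We regard $h_g=d^{-m\Pi}(g')^{t/2}\,\overline{(g')^{t/2}}$ as a holomorphic function of the two independent variables $(w,\bar w)\in\DD^2$. Convergence means locally uniform convergence in the bidisk. As in \eqref{eq:bm}, we have $\sum_{\mathcal G_N}h_g(0)\le CN$. By Koebe distortion, the averages \eqref{eq:H} form a normal family.

\begin{lemma}\label{lem:span}
The closed complex linear span $\mathcal V$ of $\mathcal H$ contains every monomial $w^j\bar w^k$.
\end{lemma}

\begin{proof}
Compose the inverse branches on $\Delta$ with $g_0$. Since Theorem \ref{thm:rigidity} fails, we obtain $h\in\mathcal H$ with $h(0)>0$.

Replacing each $g$ by $g\circ\psi$, we see that $\mathcal V$ is invariant under
\[
h\mapsto|\psi'|^t\,h\circ\psi
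\]
for every symmetry $\psi\colon\DD\to\DD$. In particular, it is invariant under the dilation $w\mapsto w/\lambda$.

It follows that $\mathcal V$ contains the homogeneous parts of its elements. Indeed, fix an eigenvalue of the dilation. A polynomial in the dilation removes the finitely many other eigenvalues of at least the same modulus. Normalised iterates then converge to the component belonging to the chosen eigenvalue. In particular, $1\in\mathcal V$.

Suppose that $\mathcal V$ contains all polynomials of degree at most $n$, and let $j+k=n$. Apply the operator above to $(w-\psi(0))^j(\bar w-\overline{\psi(0)})^k$. The part of degree $n+1$ of the result is a nonzero multiple of
\[
(t+j)\,N_\psi(0)\,w^{j+1}\bar w^k+(t+k)\,\overline{N_\psi(0)}\,w^j\bar w^{k+1}.
\]
Using both symmetries of Lemma \ref{lem:two}, we obtain the two monomials separately.
\end{proof}

We now transport Proposition \ref{prop:EL} to the periodic point. Let $\mathcal P_M$ be the span of the functions $z^l$ and $F^l(F')^2$ with $0\le l<M$. A \emph{test measure of order $M$} is a finitely supported complex measure $\mu$ on $\HH$ which annihilates $\mathcal P_M$. For such a measure put
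\[
k_\mu(\xi)=\int\frac{F'(z)^2\,d\mu(z)}{F(z)-\xi},\qquad v_\mu(x)=\int\frac{d\mu(z)}{(z-x)^2}.
\]
These functions are holomorphic near $J'$ and $\R$, respectively, and vanish at infinity to order greater than $M$.

For a polynomial $h$ in $w$ and $\bar w$, define
\[
\EE_\mu(h)=\int\bigl(t\,h\,k_\mu'+2\,\partial h\,k_\mu\bigr)\,d\rho+2\Pi\int(h\circ F)\,v_\mu\,d\sigma .
\]
By Lemma \ref{lem:flat}, the integrals converge absolutely if $M$ is large in terms of the degree of $h$.

\begin{lemma}\label{lem:null}
For every $j$ there is an $M$ such that $\EE_\mu(|w|^{2j})=0$ for all test measures of order $M$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:span}, it suffices to show that $\EE_\mu$ annihilates the homogeneous part of degree $2j$ of each $h\in\mathcal H$, with $M$ depending only on $j$. Let $h$ be the limit of \eqref{eq:H}.

For a branch $g$ and $|w|,|\xi|\le r$ we have
\[
\frac{g'(w)^2}{(g(w)-g(\xi))^2}=\frac1{(w-\xi)^2}+\frac{N_g(\xi)}{w-\xi}+O(1),
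\]
where the remainder is holomorphic and uniformly bounded. Also $tN_gh_g=2\partial h_g$. Let $z$ be near the vertex of a sector and put $w=F(z)$. By \eqref{eq:ag} and \eqref{eq:pull},
\begin{equation}\label{eq:local}
\begin{split}
d^{-2m}\EE(a_g(z))={}&F'(z)^2\int_{|\xi|<r}\Bigl(\frac{t\,h_g(\xi)}{(w-\xi)^2}+\frac{2\partial h_g(\xi)}{w-\xi}\Bigr)d\rho(\xi)\\
&+2\Pi\int_{R<r}\frac{h_g(F(x))\,d\sigma(x)}{(z-x)^2}\\
&+F'(z)^2A_g(w)+2\Pi\int\frac{d\tau_g(x)}{(z-x)^2}.
\end{split}
\end{equation}
Here $A_g$ is holomorphic in $|w|<r/2$, where it satisfies
\[
|A_g|\le Ch_g(0)+C\int\frac{|g'(0)|^2\,d\nu^*(\zeta)}{(|g'(0)|+|g(0)-\zeta|)^2}.
\]

Fix a small disk $U\subset\frac12\DD$ such that $\Lambda(U)$ lies in the basin and $G\circ\Lambda$ varies on $U$ by a factor less than $d$. The sets $g(U)$, over all branches of all lengths, are pairwise disjoint and lie in a bounded set. Their areas are comparable to $|g'(0)|^2$, and $|g'(0)|\ge e^{-CN}$ for $g\in\mathcal G_N$. Therefore
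\[
\sum_{g\in\mathcal G_N}|A_g|\le CN+C\sup_{\zeta\in J}\int_{|w|<C}\frac{dA(w)}{(e^{-CN}+|w-\zeta|)^2}\le CN.
\]
The measure $\frac1N\sum_{\mathcal G_N}\tau_g$ has bounded mass on unit intervals. By \eqref{eq:flat}, it gives mass at most $C(A)D^{-Ak}$ to $[-D^{-k},D^{-k}]$.

Now fix a large $n$. Substitute $z/D^n$ for $z$ in \eqref{eq:local}, multiply by $D^{-2n}$, and integrate against $\mu$. Then sum over $\mathcal G_N$ and divide by $N$.

Consider the left side. The images under the maps $a_g$ of a fixed compact neighbourhood of $D^{-n}\operatorname{supp}\mu$ have bounded overlap modulo $1$. They lie in $\{c(n)d^{-N}<y<1\}$. By the mean value property and Proposition \ref{prop:EL}, the left side is $O(N^{-1/2})$ and tends to zero.

On the right side, the two terms in the last line of \eqref{eq:local} contribute $O(|\lambda|^{-nM})$ and $O(D^{-nM})$, uniformly in $N$. This is because $\mu$ has order $M$.

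Let $N\to\infty$, and put $h_n(w)=h(\lambda^{-n}w)$. Using the homogeneity of $\rho$ and $\sigma$, we arrive at
\begin{multline*}
\int_{|\xi|<r|\lambda|^n}\bigl(t\,h_nk_\mu'+2\,\partial h_n\,k_\mu\bigr)\,d\rho
+2\Pi\int_{R<r|\lambda|^n}(h_n\circ F)\,v_\mu\,d\sigma\\
=O\bigl(\kappa^n(|\lambda|^{-nM}+D^{-nM})\bigr).
\end{multline*}
Insert the Taylor expansion $h=\sum c_{kl}w^k\bar w^l$. For large $M$, Lemma \ref{lem:flat} controls both the Taylor remainder and the tails of the integrals. We get
\[
\sum_{k+l\le2j}c_{kl}\,\EE_\mu(w^k\bar w^l)\,(\lambda^k\bar\lambda^l)^{-n}=O(|\lambda|^{-n(2j+1)}),\qquad n\to\infty.
\]
Every geometric sequence on the left decays more slowly than the right side. Hence the total coefficient of each of them is zero. Adding those with $k+l=2j$ completes the proof.
\end{proof}

It remains to see that the two terms of $\EE_\mu(|w|^{2j})$ cannot balance when $j$ is large. The first one feels the size of $\Theta$ at the point of observation. The second one feels its size on the boundary.

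\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Put $h=|w|^{2j}$ and $\alpha=2j+t+\Pi/\chi$. The measures $h\rho$ and $(h\circ F)\sigma$ are homogeneous, under $\lambda$ and $D$ respectively, with the common factor $|\lambda|^\alpha=D^{\chi\alpha}$. Choose even integers $n,m$ with
\[
2<\alpha-n\le4,\qquad 2<\chi\alpha-m\le4.
\]
We let $j\to\infty$ along a sequence for which $\chi\alpha-m\to\gamma\ne3$. Such a sequence exists. If $\chi\ne1$, consecutive values of $\chi\alpha$ differ by $2\chi$, which is not an even integer since $0<\chi<2$. If $\chi=1$, then $\chi\alpha=2j+B+1$, and $0<B<1$ by \eqref{eq:classical}.

\emph{Step 1: an identity with few free parameters.}
The kernel
\[
k_n(w,\xi)=\frac{(w/\xi)^n}{w-\xi}
\]
differs from $1/(w-\xi)$ by a polynomial in $w$. Define
\begin{align*}
U_j(w)&=\int\bigl(t\,h(\xi)\,\partial_\xi k_n(w,\xi)+2\,\partial h(\xi)\,k_n(w,\xi)\bigr)\,d\rho(\xi),\\
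T_j(z)&=2\Pi\int\partial_xk_m(z,x)\,h(F(x))\,d\sigma(x),
\end{align*}
with the convention that $n$ is replaced by $n+4$ on $|\xi|>1$, and $m$ by $m+4$ on $|x|>1$. By homogeneity the integrals converge absolutely. On compact subsets of $F(\HH)$,
\begin{equation}\label{eq:U}
|U_j(w)|\le Cj\,|w|^n .
\end{equation}

By Lemma \ref{lem:null}, the function $X_j=U_j(F)(F')^2+T_j$ is annihilated by all test measures of some order $M$. Thus $X_j\in\mathcal P_M$.

Let $\mathcal Q$ be the span of $z^{m+l}$ and $F^{n+l}(F')^2$ with $0\le l\le3$. Consider the operator $\mathcal DX(z)=D^2X(Dz)$. Dilation only moves the place where we switch kernels, so $(\mathcal D-|\lambda|^\alpha)X_j\in\mathcal Q$.

The functions spanning $\mathcal P_M$ are eigenfunctions of $\mathcal D$, with eigenvalues $D^{l+2}$ and $\lambda^{l+2}$. Those with eigenvalue $|\lambda|^\alpha$ belong to $\mathcal Q$. Hence $X_j\in\mathcal Q$. In other words,
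\begin{equation}\label{eq:final}
U_j(F)(F')^2+T_j=z^mp_j(z)+F^nq_j(F)(F')^2,
\end{equation}
where $p_j$ and $q_j$ are polynomials of degree at most $3$.

\emph{Step 2: the size of $T_j$.}
By Lemma \ref{lem:theta}, there are a number $\vartheta$ and a closed disk $O\subset\HH$ such that
\[
\max_O\Theta<\vartheta,\qquad\sigma\{\Theta>\vartheta\}>0.
\]
The measure $x^{-m}|F|^{2j}\sigma$ is positive. Its mass $S_j$ on $\{1\le|x|<D\}$ satisfies $S_j\ge c\,\vartheta^{2j}$.

After division by $S_j$, a subsequence of these measures converges to a nonzero positive measure $\sigma_\infty$ with $\sigma_\infty(DA)=D^\gamma\sigma_\infty(A)$. We have
\[
\partial_xk_m(z,x)=\Bigl(\frac zx\Bigr)^m\Bigl(\frac1{(z-x)^2}-\frac m{x(z-x)}\Bigr).
\]
Thus, along a further subsequence, $T_j/(2\Pi\,mS_jz^m)$ converges locally uniformly in $\HH$. The limit $T_\infty$ is a regularised Cauchy transform, whose imaginary part has the boundary distribution $\pi\sigma_\infty/x$ on $\R\setminus\{0\}$.

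The function $T_\infty$ is not a polynomial. Otherwise $\sigma_\infty$ would have a polynomial density. By homogeneity this density would be a monomial of degree $\gamma-1\in[1,3]$. Positivity would then force $\gamma=3$.

\emph{Step 3: the contradiction.}
Divide \eqref{eq:final} by $\Xi_jz^m$, where $\Xi_j=\max(2\Pi\,mS_j,\|p_j\|)$. On $O$ we have $|F^n/z^m|\asymp\Theta^{2j}$. By \eqref{eq:U}, the first term on the left tends to zero on $O$. The terms containing $T_j$ and $p_j$ stay bounded on $O$, and hence so does the term containing $q_j$.

Since $\Theta$ is real-analytic and not constant, $O$ contains disks $O_1,O_2$ with $\sup_{O_1}\Theta<\inf_{O_2}\Theta$. The polynomials $q_j$ lie in a fixed finite-dimensional space. Boundedness on $O_2$ therefore gives $\|q_j\|/\Xi_j\le C(\inf_{O_2}\Theta)^{-2j}$. So the term containing $q_j$ tends to zero on $O_1$.

In the limit we obtain $c\,T_\infty=p_\infty$ on $O_1$, where $p_\infty$ is a polynomial and $\max(c,\|p_\infty\|)=1$. Then $c\ne0$, and $T_\infty$ is a polynomial. This contradicts Step 2.
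\end{proof}

\section{Proof of the main result}

Fix a polynomial $P$ of degree $d$ with connected Julia set $J(P)$. We consider polynomials $Q$ of degree $d$ close to $P$, whose Julia sets may be disconnected. Put
\[
G_Q=\frac1{2\pi}\lim_{n\to\infty}d^{-n}\log^+|Q^n|.
\]
The function $G_Q(w)$ is jointly continuous in $(Q,w)$.

Given $r_0>0$, call $m\ge1$ a \emph{good time} for $\xi$ if $\dist(Q^m(\xi),J(P))<r_0$ and $Q^m$ has an inverse branch on $\DD(Q^m(\xi),8r_0)$ taking $Q^m(\xi)$ to $\xi$. Orbits with few good times are rare.

\begin{lemma}\label{lem:count}
There are $r_0,\gamma,C>0$ and a neighbourhood $\mathcal U$ of $P$ with the following property. Let $Q\in\mathcal U$, $G_Q(w)\le1$ and $0<r\le1$. Consider the inverse branches $g$ of $Q^n$ on $\DD(w,r)$ for which $g(w)$ has fewer than $\gamma n$ good times in $[1,n]$. Their number is at most $Cr^{-2}d^{\Pi n/2}$. The number $r_0$ may be taken arbitrarily small.
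\end{lemma}

\begin{proof}
We may assume that $n$ is large. Constants will be chosen in the order $\gamma_1$, $\Gamma$, $\ell$, $\delta$, $r_0$, $\ell'$, $\Gamma_1$, with $\Gamma_1\ge\Gamma>1$. We put $\Gamma_2=10d\,\Gamma_1$.

Let $\xi=g(w)$, so that $G_Q(\xi)\le d^{-n}$. Let $S_j$ be the dyadic square of side $2^{-j}$ containing $\xi$, and put $M_j=\max_{5S_j}G_Q$. Let $j(\xi)$ be the first index with $M_j\le\Gamma_2d^{-n}$. Since $Q$ is Lipschitz on bounded sets, $j(\xi)\le C_1n$, where $C_1$ does not depend on the constants above. We only consider indices $0\le j<j(\xi)$.

The final square $S_{j(\xi)}$ nearly determines $g$. Indeed, $Q^n$ is bounded on $5S_{j(\xi)}$, so $|g'(w)|\ge c\,2^{-j(\xi)}$. The sets $g(\DD(w,r))$ are disjoint. By Koebe's theorem, at most $Cr^{-2}$ branches share a final square.

Call a square $S$ \emph{tame} if
\[
\max_{5S}G_Q\le\min\bigl(1,\ \Gamma\max_{3S}G_Q\bigr).
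\]
If $S_j$ is tame, let $m_j$ be the largest integer with $d^{m_j}M_j\le1$. Then $0\le m_j<n$, and $Q^{m_j}$ is bounded on $5S_j$. The maximum of $G_Q\circ Q^{m_j}$ on $3S_j$ is at least $1/(d\,\Gamma)$, and it is at least twice the value at $\xi$. After rescaling $S_j$ to unit size, these maps therefore belong to a normal family without constant limits. The family depends only on $\Gamma$.

Hence there is $A=A(\Gamma)$ with the following property. For every $\ell$ there is $\delta>0$ such that the set
\[
\{\zeta\in S_j:2^{-j}|(Q^{m_j})'(\zeta)|<\delta\}
\]
meets at most $A$ dyadic squares of generation $j+\ell$. Call the index $j$ \emph{free} if $S_j$ is not tame, or if $\xi$ is outside this set.

\emph{Points with at most $\gamma_1n$ free indices.}
Some residue class modulo $\ell$ contains at most $\gamma_1n/\ell$ free indices. Specify $j(\xi)$, this class, and the free indices in it. Then specify the squares $S_j$ along the class. A step from $j$ to $j+\ell$ allows $4^\ell$ choices if $j$ is free, and $A$ choices otherwise. The number of possible final squares is thus at most
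\[
C(\ell,A)\,n\,(2A)^{C_1n/\ell}\,4^{\gamma_1n}.
\]
We choose $\gamma_1$ with $4^{\gamma_1}\le d^{\Pi/8}$, and later $\ell$ with $(2A)^{C_1/\ell}\le d^{\Pi/8}$. The bound is then at most $Cd^{\Pi n/2}$.

\emph{Points with more than $\gamma_1n$ free indices.}
We show that these have at least $\gamma n$ good times.

Since $5S_{j+1}\subset3S_j$, every non-tame index with $M_j\le1$ satisfies $M_{j+1}<M_j/\Gamma$. Only boundedly many indices have $M_j>1$. For large $\Gamma$ there are therefore at most $\gamma_1n/3$ non-tame indices.

At a tame free index, $Q^{m_j}$ has the required inverse branch on the disk $\DD(Q^{m_j}(\xi),8r_0)$, provided that $r_0$ is small in terms of $\delta$. Choose $\ell'$ so large that
\[
Q^{m_j}(5S_{j+\ell'})\subset\DD(Q^{m_j}(\xi),r_0/2).
\]
The inequality $M_{j+\ell'}\ge M_j/\Gamma_1$ fails for at most $\ell'+C\ell'n/\log\Gamma_1$ indices. For large $\Gamma_1$ this is at most $\gamma_1n/3$.

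At each remaining free index, the disk $\DD(Q^{m_j}(\xi),r_0/2)$ contains a point where $G_Q\ge10/\Gamma_2$, while $G_Q\le1/\Gamma_2$ at its centre. Choose $\mathcal U$ so that $|G_Q-G_P|\le1/\Gamma_2$. By Harnack's inequality, $G_P$ cannot be harmonic in $\DD(Q^{m_j}(\xi),r_0)$. This disk therefore meets $J(P)$, and $m_j$ is a good time unless it is zero.

Finally, at these indices $\delta\le2^{-j}|(Q^{m_j})'(\xi)|\le C$. Hence each time arises from boundedly many indices $j$.
\end{proof}

Theorem \ref{thm:main} will follow from a local statement which does not require $Q$ to have connected Julia set.

\begin{theorem}\label{thm:local}
There are $\eta>0$ and a neighbourhood $\mathcal U$ of $P$ such that
\[
\sum_{Q^n(\xi)=w}|(Q^n)'(\xi)|^{-t}\le C(r)\,d^{n(\Pi-\eta)},\qquad n\ge0,
\]
whenever $Q\in\mathcal U$, $G_Q(w)\le1$, and $\DD(w,r)$ avoids the forward orbits of the critical values of $Q$.
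\end{theorem}

\begin{proof}
We may assume $r\le1$. Let $Z_n$ be the sum multiplied by $d^{-n\Pi}$. Take $r_0,\gamma,\mathcal U$ from Lemma \ref{lem:count}, in such a way that $G_Q\le1$ on the $r_0$-neighbourhood of $J(P)$.

An inverse branch on $\DD(w,r)$ has bounded image, so $|g'(w)|\le C/r$. Hence the preimages with fewer than $\gamma n$ good times contribute at most $C(r)d^{-\Pi n/2}$ to $Z_n$.

Fix a large integer $T$, and define
\[
k_m=\sup_{\dist(w',J(P))<r_0}\ d^{-m\Pi}\sum_g|g'(w')|^t.
\]
Here $g$ runs over the inverse branches of $Q^m$ on $\DD(w',8r_0)$ for which $g(w')$ has at most $T$ good times in $[1,m]$.

If $n>T/\gamma$, each of the remaining preimages has at least $T$ good times. Cut its orbit at the $i$th good time, and average over $1\le i\le T$. The chain rule gives
\begin{equation}\label{eq:renewal}
Z_n\le C(r)\,d^{-\Pi n/2}+\frac1T\sum_{m=1}^nk_mZ_{n-m},\qquad n>T/\gamma.
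\end{equation}

For $m>T/\gamma$, Lemma \ref{lem:count} gives $k_m\le Cd^{-\Pi m/2}$.

To treat $m\le T/\gamma$, choose finitely many points $p_i\in J(P)$ forming an $r_0$-net, and put $\Delta_i=\DD(p_i,4r_0)$. As $Q\to P$, distinct inverse branches of $Q^m$ converge along subsequences to distinct inverse branches of $P^m$. We shrink $\mathcal U$, depending on $T$, and use Koebe distortion to get
\[
k_m\le C\sum_ib_m(\Delta_i)+\frac1T,\qquad m\le T/\gamma.
\]

Denote these two upper bounds for $k_m$ by $\bar k_m$. They do not depend on $Q$, and the constants $C$ in them do not depend on $T$. By Theorem \ref{thm:rigidity}, we can choose $T$ so that $\frac1T\sum\bar k_m<\frac12$. Then choose $0<\eta<\Pi/2$ with $\frac1T\sum\bar k_md^{\eta m}\le\frac34$.

For $n\le T/\gamma$ we trivially have $Z_n\le C(r)$. Induction in \eqref{eq:renewal} now yields $Z_n\le C(r)d^{-\eta n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
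The connectedness locus in degree $d$ is compact. It is therefore covered by finitely many of the neighbourhoods in Theorem \ref{thm:local}.

Let $Q$ belong to this locus, with corresponding map $f\in\mathcal F$, and take $w=f(i)$. Then $G_Q(w)=1$, and $\DD(w,1)$ lies in the basin of infinity. By \eqref{eq:chain} and Koebe distortion,
\[
\int_0^1|f'(x+id^{-n})|^t\,dx\asymp d^{n(t-1)}\sum_{Q^n(\xi)=w}|(Q^n)'(\xi)|^{-t}\le Cd^{n(B-\eta)}.
\]
The intermediate heights follow from Koebe distortion.
\end{proof}

\section{Dimension estimate for Cantor Julia sets}\label{se:cantor}

A polynomial $Q$ belongs to the \emph{shift locus} if all its critical points escape to infinity. Its pressure is
\[
\pi_Q(t)=\lim_{n\to\infty}\frac1n\log_d\sum_{Q^n(\xi)=w}|(Q^n)'(\xi)|^{-t},
\]
where $w$ is any escaping point outside the critical orbits.

Let $f_Q(\alpha)$ be the Hausdorff dimension of the set where harmonic measure on the Julia set has local dimension $\alpha$. Let $\Phi(\alpha)$ be the universal dimension spectrum of harmonic measure in plane domains. For $\alpha\ge1$ one has
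\begin{equation}\label{eq:legendre}
\begin{aligned}
f_Q(\alpha)&=\inf_{t\ge0}\bigl(t+\alpha\,\pi_Q(t)\bigr),\\
\Phi(\alpha)&=\inf_{t\ge0}\bigl(t+\alpha(B(t)+1-t)\bigr)\le2-\frac1\alpha,
\end{aligned}
\end{equation}
see \cite[(1.3), (1.4), Corollaries B and C]{BBJS}. The main theorem of \cite{BBJS} says that $\Phi(\alpha)=\sup_Qf_Q(\alpha)$, where $Q$ ranges over the shift loci of all degrees.

\begin{theorem}\label{thm:cantor}
Fix $d\ge2$, and let $Q$ range over the shift locus in degree $d$. Then
\[
\sup_Q\pi_Q(t)<B(t)+1-t\quad\text{for }0<t<2,
\]
and
\[
\sup_Qf_Q(\alpha)<\Phi(\alpha)\quad\text{for }\alpha>1.
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:local} and compactness, we have $\pi_Q(t)\le\Pi-\eta$ for all $Q$ in the shift locus which lie in some neighbourhood of the connectedness locus. We propagate this bound by the method of Binder, Makarov and Smirnov \cite{BMS}.

The wringing deformation of Branner and Hubbard \cite{BH} embeds $Q$ in a holomorphic family $Q_s$, $\re s>0$, with $Q_1=Q$. The conjugacies $H_s$ form a holomorphic motion and satisfy $G_{Q_s}\circ H_s=(\re s)\,G_Q$. The maximal escape rate of the critical points is a proper continuous function on parameter space. Thus $Q_s$ lies in the above neighbourhood when $\re s\le\eps$, for some $\eps<1$.

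Let $\mu$ be a $Q$-invariant probability measure on the Julia set, with entropy $h_\mu$. Its Lyapunov exponent
\[
L(s)=\int\log|Q_s'\circ H_s|\,d\mu
\]
is positive and harmonic in $s$. By the variational principle for hyperbolic maps,
\[
tL(s)\ge h_\mu-(\Pi-\eta)\log d\qquad\text{for }\re s=\eps.
\]
The minimum principle extends this inequality to $s=1$. Taking the supremum over $\mu$, we get $\pi_Q(t)\le\Pi-\eta$.

Now let $\alpha>1$. The expression minimised in the formula for $\Phi(\alpha)$ equals $\alpha$ at $t=0$, and it is at least $2$ for $t\ge2$. Since $2-1/\alpha<\min(\alpha,2)$, the infimum is attained at some $t\in(0,2)$. Using this $t$ in \eqref{eq:legendre}, we conclude that $f_Q(\alpha)\le\Phi(\alpha)-\alpha\eta$.
\end{proof}

\end{document}
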